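\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Scattering resonances at every scale in odd dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the number $N(r)$ of resonances of modulus at most $r$ of $-\Delta+V$ in odd dimension $d\geq3$. The potential is real, compactly supported and non-zero. It is smooth if $d\geq5$ and merely bounded if $d=3$. The known lower bounds for arbitrary potentials hold only along an unspecified sequence of radii. We prove a bound at every large radius: $N(r)\log r/r\to\infty$. Moreover $N(r)\geq cr$ outside a set of logarithmic density zero.

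The same method shows that the moduli of the resonances have no large gaps, and that the resonances cannot concentrate near the imaginary axis.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $V$ be a real, bounded, compactly supported potential on $\R^d$, with $d$ odd, and let $N(r)$ count the resonances of $-\Delta+V$ in the disc $|\lambda|\leq r$. For $d=1$, Zworski \cite{Z87} found the asymptotics of $N(r)$, which are linear. For $d\geq3$ he proved that $N(r)=O(r^d)$, \cite{Z89}. This order is attained by certain radial potentials \cite{Z89r} and by generic potentials \cite{Ch05,CH,Cu,DV}, and for a class of potentials of one sign there is a lower bound $cr^{d-1}$, \cite{LP,Va}. Lower bounds for an \emph{arbitrary} real $V\neq0$ are a long-standing problem, see \cite{Cu,SmZ,Z17}. Reality matters here, because complex potentials may have no resonances at all \cite{Ch06}.

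For smooth $V$, the existence of infinitely many resonances is due to Melrose \cite{Me} when $d=3$, and to S\'a Barreto and Zworski \cite{SBZ} in general. Christiansen \cite{Ch99} gave the first quantitative bound, and S\'a Barreto \cite{SB} improved it to
\begin{equation}\label{sb}
\limsup_{r\to\infty}\frac{N(r)}{r}>0.
\end{equation}
To our knowledge this is still the best general result. For bounded potentials in dimension three, Smith and Zworski \cite{SmZ} proved that $N(r)\to\infty$.

The bound \eqref{sb} says nothing about any particular radius, and it gives no rate at which $N(r)$ tends to infinity. The difficulty is that few resonances in the disc of radius $R$ are compatible with about $R^d$ of them just outside it, and these can dominate every trace formula. We overcome this difficulty and obtain three results.

(i) We prove a lower bound for $N(r)$ which holds for all large $r$, and we show that the linear bound in \eqref{sb} holds for almost all $r$ in the sense of logarithmic density. This includes bounded potentials in dimension three.

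(ii) We show that resonances occur at every scale. Every large annulus of a suitable fixed ratio contains at least $r^{1-\varepsilon}$ of them. For smooth $V$, the ratio of consecutive moduli tends to one.

(iii) We show that the resonances outside a sector about the negative imaginary axis have the same order of growth as all the resonances.

As in \cite{Ch99,SB,Z97}, we work with a canonical product over the resonances and use the scattering phase to control it on one side of the real axis. The new ingredient is an inequality, Lemma \ref{interpolation}, for the logarithmic derivative of this product. It shows that the resonances beyond radius $R$ are felt at radius $R/K$ only through a factor $R^{O(1/K)}$. This factor is bounded when $K=\log R$.

Our bounds fall far short of the order $r^d$ which has been conjectured for all real potentials \cite{SmZ,Z17}, and we do not decide whether $N(r)\geq cr$ for all large $r$. We do show that the rate $r/\log r$ is the exact limit of what follows from the properties of the canonical product that we use in (i).

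Here is a sample of our results.

\smallskip
\noindent{\bf Theorem}.
{\it Let $d\geq3$ be odd and let $0\neq V\in C_c^\infty(\R^d;\R)$. Then
$$
\lim_{r\to\infty}\frac{N(r)\log r}{r}=\infty,
$$
and there is $c>0$ such that $N(r)\geq cr$ outside a set of logarithmic density zero. For every $\delta>0$ and all large $r$, the annulus $r<|\lambda|\leq(1+\delta)r$ contains a resonance.}
\smallskip

Section \ref{sec:entire} contains the function theory, including an abstract counting result in subsection \ref{abstract}. Section \ref{sec:scattering} lists the facts from scattering theory that we quote. The main results, Theorems \ref{main count}, \ref{main annuli} and \ref{main sector}, are stated in subsection \ref{plan} and proved in Section \ref{sec:proofs}. An appendix shows that the abstract counting result is sharp.

\section{Preliminaries on entire functions and their zeros}
\label{sec:entire}

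\subsection{General notation}
For an entire function $f\not\equiv0$ with zeros $\lambda_j$, repeated according to multiplicity, we set
$$
n(r)=\#\{j:\ |\lambda_j|\leq r\},\qquad m(r)=\max_{|\lambda|\leq r}\log|f(\lambda)|.
$$
The letters $C$ and $c$ denote positive constants which may change from line to line. The upper logarithmic density of a measurable set $E\subset[1,\infty)$ is
$$
\limsup_{X\to\infty}\frac1{\log X}\int_{E\cap[1,X]}\frac{dr}{r}.
$$

We use the classical two constants theorem (see e.g. \cite{Ra}) in two forms.

\begin{enumerate}
\item[(T1)] Let $u$ be subharmonic near the half-disc $\{|\lambda-\lambda_0|\leq a,\ \im\lambda\leq\im\lambda_0\}$. Suppose that $u\leq\alpha$ on the diameter and $u\leq\alpha+\beta$ on the arc, where $\beta\geq0$. Then
$$u(\lambda)\leq\alpha+2\beta|\lambda-\lambda_0|/a$$
in the half-disc. Indeed, the harmonic measure of the arc at $\lambda_0+aw$ is $\frac2\pi|\arg\frac{1+w}{1-w}|\leq\frac4\pi\arctan|w|$.
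\item[(T2)] Let $U$ be a domain, $B\subset U$ a closed disc and $Y\subset U$ a compact set. There is $\theta\in(0,1)$ with the following property. If $\Psi$ is holomorphic in $U$, with $|\Psi|\leq M_1$ on $U$ and $|\Psi|\leq M_0\leq M_1$ on $B$, then $|\Psi|\leq M_0^\theta M_1^{1-\theta}$ on $Y$.
\end{enumerate}

\subsection{Functions controlled in a half-plane}

\begin{defi}\label{class}
An entire function $f$ belongs to the class $\E$ if there are constants $A\geq1$ and $q\geq1$ such that:
\begin{enumerate}
\item[(E1)] $\log|f(\lambda)|\leq A(1+|\lambda|)^q$ for all $\lambda\in\C$;
\item[(E2)] if $\im\lambda\geq A$, then $f(\lambda)\neq0$ and $|f'(\lambda)/f(\lambda)|\leq A/\im\lambda$;
\item[(E3)] $f$ has infinitely many zeros.
\end{enumerate}
We say that $f\in\E$ is regular if for every $M\geq2$ there is a rational function $Q_M$ such that
$$
\frac{f'(\lambda)}{f(\lambda)}=Q_M(\lambda)+O(|\lambda|^{-M}),\qquad \im\lambda\geq|\lambda|/2,\quad |\lambda|\to\infty.
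$$
\end{defi}

Let $f\in\E$. Integrating $f'/f$ along the polygonal path through $iA$, $i|\lambda|$, $\re\lambda+i|\lambda|$ and $\lambda$ gives
\begin{equation}\label{upper}
\big|\log|f(\lambda)|\big|\leq C\log(2+|\lambda|),\qquad\im\lambda\geq A.
\end{equation}
Jensen's formula and (E1) give, for large $r$,
\begin{equation}\label{jensen}
n(r)\leq Cm(2r)\leq Cr^q.
\end{equation}

\subsection{A counting result valid at every radius}
\label{abstract}

\begin{prop}\label{counting}
Let $f\in\E$.
\begin{enumerate}[{\rm (a)}]
\item\label{cta} We have $m(R/\log R)\leq Cn(R)$ for all large $R$, and $n(R)\log R/R\to\infty$.
\item\label{ctb} Either $cR\leq n(R)\leq CR$ for all large $R$, or $n(R)/R\to\infty$ as $R\to\infty$ outside a set of logarithmic density zero.
\end{enumerate}
\end{prop}

The proof rests on three lemmas. The first is a standard Phragm\'en--Lindel\"of argument.

\begin{lem}\label{growth}
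If $f\in\E$, then either $cr\leq m(r)\leq Cr$ for all large $r$, or $m(r)/r\to\infty$.
\end{lem}
\begin{proof}
Suppose that $\tau=\liminf m(r)/r$ is finite. By \eqref{upper}, there are $C,\alpha\geq0$ such that
$$
u(\lambda)=\log|f(\lambda)|-C\log|\lambda-i(A+2)|
$$
is at most $\alpha$ on the line $\im\lambda=A$. Apply (T1) with $\lambda_0=iA$ and $a=r-A$, noting that $u\leq m(r)$ on the arc. Letting $r\to\infty$ along a suitable sequence gives $u(\lambda)\leq\alpha+2\tau|\lambda-iA|$ for $\im\lambda\leq A$. Together with \eqref{upper}, this yields
$$m(r)\leq2\tau r+O(\log r).$$
If $\tau=0$, then $f$ is a polynomial, contrary to (E3). So $\tau>0$ and the first alternative holds.
\end{proof}

For $R>0$ we set
$$
h_R(\lambda)=\frac{f'(\lambda)}{f(\lambda)}-\sum_{|\lambda_j|\leq R}\frac1{\lambda-\lambda_j}.
$$
This function is holomorphic in the disc $|\lambda|\leq R$.

\begin{lem}\label{local}
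If $f\in\E$ and $R$ is large, then $|h_R(\lambda)|\leq Cm(2R)/R$ for $|\lambda|\leq R/2$.
\end{lem}
\begin{proof}
The entire function $g=f/\prod_{|\lambda_j|\leq R}(\lambda-\lambda_j)$ satisfies $|g|\leq e^{m(2R)}R^{-n(R)}$ on the circle $|\lambda|=2R$, and hence inside it. Therefore
$$
u=m(2R)-n(R)\log R-\log|g|
$$
is non-negative and harmonic in $|\lambda|<R$. By \eqref{upper}, \eqref{jensen} and Lemma \ref{growth},
$$
u(iR/4)\leq m(2R)+n(R)\log2+C\log R\leq Cm(2R).
$$
Harnack's inequality and the gradient estimate for positive harmonic functions give $|\nabla u|\leq Cm(2R)/R$ for $|\lambda|\leq R/2$. Since $|\nabla u|=|g'/g|=|h_R|$, the assertion follows.
\end{proof}

\begin{lem}\label{interpolation}
Let $f\in\E$. There are constants $C$ and $\rho_0$ such that, for all $\rho\geq\rho_0$ and all $K\geq32$,
$$
m(\rho)\leq C\big(n(R)+\log R\big)^{1-16/K}\,m(2R)^{16/K},\qquad R=K\rho.
$$
\end{lem}
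\begin{proof}
All constants in this proof are independent of $K$. We take $\rho_0\geq2A$ large and set
$$\nu=n(R)+\log R,\qquad T=\max\{1,m(2R)/\nu\}.$$
Consider the lower half-disc with centre $i\rho$ and radius $R/4$. It contains the disc $|\lambda|\leq\rho$ and is contained in the disc $|\lambda|\leq R/2$.

Every zero has imaginary part less than $A\leq\rho/2$. On the diameter we therefore have, by (E2),
$$
|h_R|\leq\frac{A+2n(R)}{\rho}\leq\frac{C\nu}{\rho}.
$$
On the arc, Lemma \ref{local} gives $|h_R|\leq C\nu T/\rho$. Applying (T1) to $\log|h_R|$, we obtain
$$
|h_R(\lambda)|\leq\frac{C\nu}{\rho}\,T^{16/K},\qquad|\lambda|\leq\rho.
$$
For such $\lambda$ we also have $|\lambda-\lambda_j|\leq|i\rho-\lambda_j|+2\rho\leq5|i\rho-\lambda_j|$. Hence
\begin{align*}
\log|f(\lambda)|&=\log|f(i\rho)|+\re\int_{i\rho}^{\lambda}h_R+\sum_{|\lambda_j|\leq R}\log\frac{|\lambda-\lambda_j|}{|i\rho-\lambda_j|}\\
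&\leq C\log\rho+C\nu T^{16/K}+n(R)\log5\leq C\nu T^{16/K}.
\end{align*}
Finally, $\nu\leq Cm(2R)$ by \eqref{jensen} and Lemma \ref{growth}, so that $T\leq Cm(2R)/\nu$.
\end{proof}

We can now prove the counting result. The treatment of the exceptional set follows a familiar pattern in value distribution theory, compare \cite{Ha}.

\begin{proof}[Proof of Proposition \ref{counting}]
Take $K=\log R$ in Lemma \ref{interpolation}. By (E1), the factor $m(2R)^{16/\log R}$ is bounded. Thus $m(R/\log R)\leq C(n(R)+\log R)$. The term $\log R$ can be absorbed, by Lemma \ref{growth}, and so
\begin{equation}\label{allR}
m(R/\log R)\leq Cn(R).
\end{equation}

Next fix $K\geq32$ and let $E_K$ be the set of $R\geq1$ for which $m(2R)>e^Km(R/K)$. If $R\notin E_K$ is large, then Lemma \ref{interpolation} gives
$$m(R/K)^{1-16/K}\leq Ce^{16}(n(R)+\log R)^{1-16/K}.$$
Since $1-16/K\geq1/2$, it follows that
\begin{equation}\label{goodR}
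m(R/K)\leq C(n(R)+\log R),\qquad R\notin E_K,\quad R\text{ large}.
\end{equation}

{\bf Case 1:} Suppose that $cr\leq m(r)\leq Cr$ for large $r$. Then $E_K$ is bounded if $K$ is large enough. By \eqref{goodR} and \eqref{jensen} we have $cR\leq n(R)\leq CR$ for all large $R$. Both assertions follow.

{\bf Case 2:} Suppose that $m(r)/r\to\infty$. Then \eqref{allR} shows that $n(R)\log R/R\to\infty$, which proves \eqref{cta}.

The function $\phi(x)=\log m(e^x)$ is non-decreasing and satisfies $0\leq\phi(x)\leq(q+1)x$ for $x\geq x_0$, say. Consequently
$$
\int_{x_0+\log K}^{X}\big(\phi(x+\log2)-\phi(x-\log K)\big)\,dx\leq\log(2K)\,\phi(X+\log2).
$$
The integrand is non-negative, and it exceeds $K$ when $e^x\in E_K$. Hence $E_K$ has upper logarithmic density at most $(q+1)\log(2K)/K$.

For $M\in\mathbb{N}$, let $F_M=\{R\geq1:\ n(R)\leq MR\}$. By \eqref{goodR}, the set $F_M\setminus E_K$ is bounded for every $K$. So $F_M$ has logarithmic density zero. Choose an increasing sequence $X_M\to\infty$ such that
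$$\int_{F_M\cap[1,X]}\frac{dr}r\leq\frac{\log X}M,\qquad X\geq X_M.$$
The sets $F_M$ increase with $M$, so $E=\bigcup_M\big(F_M\cap[X_M,X_{M+1})\big)$ has logarithmic density zero. Outside $E$ we have $n(R)/R\to\infty$. This proves \eqref{ctb}.
\end{proof}

\section{Preliminaries on scattering theory and the statements of the main results}
\label{sec:scattering}

\subsection{Resonances and the scattering phase}\label{facts}

Let $d\geq3$ be odd and let $V\in L^\infty_c(\R^d;\R)$. The resolvent $(-\Delta+V-\lambda^2)^{-1}$ continues meromorphically from $\im\lambda>0$ to $\C$ as an operator from $L^2_c$ to $L^2_{\rm loc}$. Its poles are the resonances, and $N(r)$ counts those with $|\lambda|\leq r$, with multiplicity. We write $S(\lambda)$ for the scattering matrix. The scattering phase is the real function $\sigma$ on $\R$ with $\sigma(0)=0$ and $2\pi i\,\sigma'=(\det S)'/\det S$.

\begin{defi}
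A potential $V\in L^\infty_c(\R^d;\R)$ is admissible if $V\neq0$ and either $d=3$ or $V$ is smooth.
\end{defi}

We use the following four facts. A general reference is \cite[Chapter 3]{DZ}.

\begin{enumerate}
\item[(F1)] The resonances are invariant under $\lambda\mapsto-\bar\lambda$, with multiplicity. Only finitely many lie in $\im\lambda\geq0$, and these are on the imaginary axis. Moreover $N(r)=O(r^d)$, \cite{Z89}.

\item[(F2)] Let $\lambda_j$ be the non-zero resonances, and set
$$
P(\lambda)=\prod_j\Big(1-\frac{\lambda}{\lambda_j}\Big)e^{p(\lambda/\lambda_j)},\qquad p(z)=\sum_{k=1}^d\frac{z^k}{k}.
$$
Then $\det S(\lambda)=\pm e^{g(\lambda)}P(-\lambda)/P(\lambda)$ for an odd polynomial $g$, \cite{DZ,Z97}. In particular, $\sigma'$ is smooth and even.

\item[(F3)] If $V$ is admissible, then $\sigma$ differs from a real polynomial by a bounded function. If $V$ is smooth, there is an asymptotic expansion \cite{CdV,Gu}
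$$
\sigma'(\lambda)\sim\sum_{k\geq1}b_k\lambda^{d-1-2k},\qquad\lambda\to\pm\infty.
$$

\item[(F4)] If $V$ is admissible, there are infinitely many resonances \cite{Me,SBZ,SmZ}.
\end{enumerate}

For smooth $V$, the first assertion in (F3) follows from the second, since all the exponents are even. For bounded $V$ and $d=3$, it follows from the classical formula \cite{Ne}
$$
\det S(\lambda)=\exp\Big(-\frac{i\lambda}{2\pi}\int V\Big)\,\frac{\det_2(1+G(-\lambda))}{\det_2(1+G(\lambda))},
$$
where $G(\lambda)$ has kernel $|V(x)|^{1/2}\frac{e^{i\lambda|x-y|}}{4\pi|x-y|}|V(y)|^{1/2}\operatorname{sgn}V(y)$. Indeed, the Hilbert--Schmidt norm $\|G(\lambda)\|_2$ is independent of $\lambda\in\R$, and $\|G(\lambda)\|\to0$ as $\lambda\to\pm\infty$. For large $|\lambda|$, the series $\sum_{k\geq2}(-1)^{k+1}{\rm Tr}(G(\lambda)^k)/k$ is therefore a continuous logarithm of $\det_2(1+G(\lambda))$, and it is bounded by $\|G(0)\|_2^2$.

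\subsection{The main results and the plan of the proofs}\label{plan}

\begin{thm}\label{main count}
Let $V$ be admissible.
\begin{enumerate}[{\rm (a)}]
\item We have $N(r)\log r/r\to\infty$ as $r\to\infty$.
\item Either $cr\leq N(r)\leq Cr$ for all large $r$, or $N(r)/r\to\infty$ as $r\to\infty$ outside a set of logarithmic density zero.
\end{enumerate}
\end{thm}

In both cases of (b), we have $N(r)\geq cr$ outside a set of logarithmic density zero. This contains \eqref{sb}. The next result localises the lower bound to annuli.

\begin{thm}\label{main annuli}
Let $V$ be admissible.
\begin{enumerate}[{\rm (a)}]
\item\label{anna} For every $\varepsilon>0$ there is $L>1$ such that, for all large $r$,
$$N(Lr)-N(r)\geq r^{-\varepsilon}N(r)\geq r^{1-2\varepsilon}.$$
\item\label{annb} If $V$ is smooth, then for every $\delta>0$
$$
\lim_{r\to\infty}\frac{N((1+\delta)r)-N(r)}{\log r}=\infty.
$$
\end{enumerate}
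\end{thm}

\begin{cor}
If $V$ is smooth and admissible, and the resonances are ordered by increasing modulus, then $|\lambda_{j+1}|/|\lambda_j|\to1$.
\end{cor}

For $0<\beta<\pi/2$, let $\Sigma_\beta=\{-ite^{i\varphi}:\ t\geq0,\ |\varphi|\leq\beta\}$. Let $N_\beta(r)$ count the resonances with $|\lambda|\leq r$ which lie outside $\Sigma_\beta$. We also set
$$
\mu=\limsup_{r\to\infty}\frac{\log N(r)}{\log r}.
$$
By (F1) and Theorem \ref{main count}, $1\leq\mu\leq d$.

\begin{thm}\label{main sector}
If $V$ is admissible and $0<\beta<\pi/(2\mu)$, then
$$
\limsup_{r\to\infty}\frac{\log N_\beta(r)}{\log r}=\mu.
$$
In particular, this holds whenever $0<\beta<\pi/(2d)$.
\end{thm}

Thus every admissible potential has infinitely many resonances which are not purely imaginary. The lower bounds of \cite{LP,Va} come from purely imaginary resonances. Whenever they apply to an admissible potential, Theorem \ref{main sector} shows that the resonances away from the imaginary axis also have order at least $d-1$. Much more precise results on sectors are known for generic potentials \cite{Ch12}.

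In subsection \ref{reduction} we use (F1)--(F4) to construct $f\in\E$ whose zeros are the non-zero resonances. This is the only place where scattering theory enters. Subsections \ref{annuli} and \ref{sectors} treat the zeros of such functions in annuli and in sectors. In each case we remove from $f'/f$ the poles in the region concerned, and propagate the resulting bound from the upper half-plane. The main results are deduced in subsection \ref{prmain}.

\section{Proofs}
\label{sec:proofs}

\subsection{From the scattering phase to an entire function}\label{reduction}

\begin{prop}\label{construction}
If $V$ is admissible, there is $f\in\E$ whose zeros are the non-zero resonances, with their multiplicities. If $V$ is smooth, then $f$ is regular.
\end{prop}
\begin{proof}
Let $b(\lambda)=\prod_{\im\lambda_j>0}(1-\lambda/\lambda_j)$. By (F1), $b$ is a polynomial and $P/b$ has no zeros in $\im\lambda\geq0$. On this half-plane we define a logarithm of $P/b$ by
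$$
\ell(\lambda)=\sum_{\im\lambda_j>0}p(\lambda/\lambda_j)+\sum_{\im\lambda_j<0}\Big(\log(1-\lambda/\lambda_j)+p(\lambda/\lambda_j)\Big),
$$
using principal branches. A term of the second sum is $O(|\lambda/\lambda_j|^{d+1})$ if $|\lambda/\lambda_j|\leq1/2$. Otherwise its imaginary part is at most $\pi+C|\lambda/\lambda_j|^d\leq C|\lambda/\lambda_j|^{d+1}$ in modulus. Since $\sum|\lambda_j|^{-d-1}<\infty$, the function $\im\ell$ has polynomial growth in $\im\lambda\geq0$.

For real $x$ we have $P(-x)=\overline{P(x)}$, by (F1). So (F2) gives
\begin{equation}\label{phase}
\im\ell'(x)=\frac{g'(x)}{2i}-\pi\sigma'(x)-\im\frac{b'(x)}{b(x)}.
\end{equation}
The argument of $b$ is bounded on $\R$. By (F3), there is a real polynomial $p_1$ such that $\psi=\im\ell-p_1$ is bounded on $\R$. Let $v$ be the Poisson integral of $\psi$.

The harmonic function $\im(\ell-ip_1)-v$ has polynomial growth and vanishes on $\R$. By reflection and Liouville's theorem, it equals $\im p_2$ for a real polynomial $p_2$. We set
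$$
f=Pe^{-ip_1-p_2}.
$$
Then $f$ has the required zeros and has finite order. It satisfies (E3) by (F4). The function $\log(f/b)=\ell-ip_1-p_2$ has the bounded imaginary part $v$, so its derivative $w$ satisfies $|w(\lambda)|\leq C/\im\lambda$. Since $f'/f=w+b'/b$, we obtain (E2).

Now let $V$ be smooth. By \eqref{phase} and (F3), $\psi'(x)$ has an asymptotic expansion in integer powers of $x$, with the same coefficients at $+\infty$ and $-\infty$. As $\psi$ is bounded, only powers $x^{-k}$ with $k\geq2$ occur. Fix $M\geq2$. Since $\im\big(i(x+i)^{-k}\big)=x^{-k}+O(|x|^{-k-1})$, we can choose real numbers $a_2,\dots,a_M$ successively so that
$$
e(x):=\psi'(x)-\im Q(x)=O(|x|^{-M-1}),\qquad Q(\lambda)=\sum_{k=2}^Mia_k(\lambda+i)^{-k}.
$$
The imaginary part of $w-Q$ is the Poisson integral of $e$, and $w-Q\to0$ as $\im\lambda\to\infty$. Hence
$$
w(\lambda)-Q(\lambda)=\frac1\pi\int_\R\frac{e(x)\,dx}{x-\lambda}.
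$$
We insert the identity
$$
\frac1{x-\lambda}=-\sum_{k=0}^{M-2}\frac{x^k}{\lambda^{k+1}}+\frac{x^{M-1}}{\lambda^{M-1}(x-\lambda)}.
$$
The function $x^{M-1}e(x)$ is integrable, so for $\im\lambda\geq|\lambda|/2$ the last term contributes $O(|\lambda|^{-M})$. Thus $f$ is regular.
\end{proof}

\subsection{Zeros in annuli}\label{annuli}

\begin{lem}\label{wide}
Let $f\in\E$ and $0<\varepsilon<1$. There is $L>1$ such that, for all large $r$,
$$n(Lr)-n(r)\geq\tfrac14r^{-\varepsilon}n(r).$$
\end{lem}
\begin{proof}
Choose $l>0$ so that $\sqrt2(q+1)\leq\varepsilon\cosh(l/4)$, and let $L=4e^{2l}$. Set $\nu=n(Lr)-n(r)$ and
$$
\Phi(\lambda)=\lambda\Big(\frac{f'(\lambda)}{f(\lambda)}-\sum_{r<|\lambda_j|\leq Lr}\frac1{\lambda-\lambda_j}\Big)
=\lambda h_{Lr}(\lambda)+\sum_{|\lambda_j|\leq r}\frac{\lambda}{\lambda-\lambda_j}.
$$
This function is holomorphic in the annulus $2r\leq|\lambda|\leq Lr/2$. For large $r$, the second expression, Lemma \ref{local} and \eqref{jensen} give $|\Phi|\leq r^{q+1}$ there. The first expression and (E2) give $|\Phi|\leq A+2\nu$ on the part of the positive imaginary axis in the annulus.

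Therefore the subharmonic function
$$
u(x,y)=\log\big|\Phi\big(i\sqrt L\,re^{x+iy}\big)\big|-\log(A+2\nu),\qquad|x|\leq l,\quad0\leq y\leq2\pi,
$$
is at most $0$ for $y\in\{0,2\pi\}$ and at most $(q+1)\log r$ for $x=\pm l$. By the maximum principle,
$$
u(x,y)\leq\sqrt2(q+1)\log r\ \frac{\cosh(x/4)\cos((y-\pi)/4)}{\cosh(l/4)}.
$$
Taking $x=0$, we find that $|\Phi|\leq(A+2\nu)r^\varepsilon$ on the circle $|\lambda|=\sqrt L\,r$. Hence
$$
n(r)=\frac1{2\pi i}\int_{|\lambda|=\sqrt Lr}\Phi(\lambda)\frac{d\lambda}{\lambda}\leq(A+2\nu)r^\varepsilon.
$$
By Proposition \ref{counting}, $r^{-\varepsilon}n(r)\to\infty$. The assertion follows.
\end{proof}

\begin{lem}\label{thin}
Let $f\in\E$ be regular and let $0<\delta\leq1$. Then
$$\frac{n((1+\delta)r)-n(r)}{\log r}\to\infty,\qquad r\to\infty.$$
\end{lem}
\begin{proof}
Fix $M\geq2$. By (E2), the rational function $Q_M$ satisfies $Q_M(\lambda)=c_M/\lambda+O(|\lambda|^{-2})$ at infinity, for some $c_M\in\C$. In what follows $r$ is large, depending on $M$ and $\delta$.

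Let $rz_1,\dots,rz_\nu$ be the zeros of $f$ in $r<|\lambda|\leq(1+\delta)r$. The function
$$
\Psi(z)=r\Big(\frac{f'}{f}-Q_M\Big)(rz)\prod_{k=1}^\nu(z-z_k)
$$
is holomorphic in $U=\{1+\delta/8<|z|<1+7\delta/8\}$. For $z\in U$ we write
\begin{equation}\label{split}
r\frac{f'(rz)}{f(rz)}=rh_{4r}(rz)+\sum_{|\lambda_j|\leq4r}\frac1{z-\lambda_j/r}.
\end{equation}
The poles at the points $z_k$ are cancelled by the product in $\Psi$, each factor of which has modulus at most $4$. Every other term of the sum is bounded by $8/\delta$. By Lemma \ref{local} and \eqref{jensen}, $|\Psi|\leq4^\nu r^{q+1}$ on $U$.

On the disc $B=\{|z-i(1+\delta/2)|\leq\delta/8\}$, regularity gives $|\Psi|\leq4^\nu r^{2-M}$. By (T2), there is $\theta>0$, depending only on $\delta$, such that
$$
|\Psi(z)|\leq4^\nu r^{q+1-(M-2)\theta},\qquad1+\delta/4\leq|z|\leq1+3\delta/4.
$$

By Chebyshev's theorem, a monic polynomial of degree $\nu$ has modulus at least $(\delta/8)^\nu$ at some point of any interval of length $\delta/2$. So we can choose $s\in[1+\delta/4,1+3\delta/4]$ with $\prod_k\big|s-|z_k|\big|\geq(\delta/8)^\nu$. Then $f$ has no zeros on the circle $|\lambda|=sr$, and the argument principle gives
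$$
|n(sr)-c_M|=\Big|\frac1{2\pi i}\int_{|z|=s}\frac{\Psi(z)\,dz}{\prod_k(z-z_k)}\Big|\leq2\Big(\frac{32}{\delta}\Big)^\nu r^{q+1-(M-2)\theta}.
$$
By (E3), the left hand side exceeds $2$ for large $r$. Thus
$$\nu\log(32/\delta)\geq\big((M-2)\theta-q-1\big)\log r.$$
Since $M$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Zeros outside a sector}\label{sectors}

\begin{lem}\label{sector}
Let $f\in\E$, let $\mu=\limsup\log n(r)/\log r$, and let $0<\beta<\pi/(2\mu)$. If $n_\beta(r)$ counts the zeros with $|\lambda|\leq r$ outside $\Sigma_\beta$, then $\limsup\log n_\beta(r)/\log r=\mu$.
\end{lem}
\begin{proof}
By Proposition \ref{counting} \eqref{cta} and \eqref{jensen}, $\mu\geq1$ and $f$ has order exactly $\mu$. (For the scattering determinant, a similar equality of orders appears in \cite{Ch05}.) Suppose, for a contradiction, that $n_\beta(r)=O(r^\kappa)$ with $0<\kappa<\mu$.

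Fix $\gamma$ with $\beta<\gamma<\pi/(2\mu)$, and set
$$
U_0=\{\tfrac12<|z|<2\}\setminus\Sigma_\beta,\qquad U=\{\tfrac23<|z|<\tfrac32\}\setminus\Sigma_{(\beta+\gamma)/2}.
$$
The set $U$ is connected and relatively compact in $U_0$. Let $Y$ be the closed arc of the unit circle outside the interior of $\Sigma_\gamma$.

For large $r$, let $rz_1,\dots,rz_\nu$ be the zeros of $f$ in $rU_0$, so that $\nu=O(r^\kappa)$. The function
$$
\Psi(z)=r\frac{f'(rz)}{f(rz)}-\sum_{k=1}^\nu\frac1{z-z_k}
$$
is holomorphic in $U_0$. By \eqref{split} and Lemma \ref{local}, it is $O(r^{\mu+\varepsilon})$ on $U$ for every $\varepsilon>0$. By (E2), it is $O(r^\kappa)$ on the disc $|z-i|\leq1/8$. By (T2), there is $\theta>0$, independent of $\varepsilon$, such that
$$
\max_Y|\Psi|=O(r^{\mu'}),\qquad\mu'=\theta\kappa+(1-\theta)(\mu+\varepsilon).
$$
We choose $\varepsilon$ so that $\kappa<\mu'<\mu$. Integrating $\Psi$ along $Y$ from $i$ to $z$, and using $|z-z_k|\leq3$ and $|i-z_k|\geq1/2$, we obtain
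$$
\log|f(rz)|\leq\log|f(ir)|+2\pi\max_Y|\Psi|+\nu\log6\leq Cr^{\mu'},\qquad z\in Y.
$$
Thus $\log|f(\lambda)|\leq C(1+|\lambda|)^{\mu'}$ outside the interior of $\Sigma_\gamma$.

On $\Sigma_\gamma$ we have $\re(i\lambda)^{\mu'}\geq\cos(\mu'\gamma)|\lambda|^{\mu'}$, and $\cos(\mu'\gamma)>0$. For large $C'$, the function $f(\lambda)\exp(-C'(i\lambda)^{\mu'})$ is therefore bounded on the boundary of $\Sigma_\gamma$. Its order is at most $\mu<\pi/(2\gamma)$, so it is bounded in $\Sigma_\gamma$ by the Phragm\'en--Lindel\"of principle. Hence $f$ has order at most $\mu'<\mu$, a contradiction.
\end{proof}

\subsection{Proof of the main results}\label{prmain}

Let $f$ be given by Proposition \ref{construction}. The difference $N(r)-n(r)$ is constant, being the multiplicity of the resonance at zero. Theorem \ref{main count} now follows from Proposition \ref{counting}.

For Theorem \ref{main annuli} \eqref{anna} we may assume that $\varepsilon<1$. The first inequality follows from Lemma \ref{wide}, applied with $\varepsilon/2$, and the second follows from Theorem \ref{main count}. Theorem \ref{main annuli} \eqref{annb} follows from Lemma \ref{thin}, and Theorem \ref{main sector} follows from Lemma \ref{sector}. \qed

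\appendix
\section{Sharpness of the counting result}

We show that no rate can be attached to the limit in Proposition \ref{counting} \eqref{cta}. The example is an entire function in $\E$, and we do not claim that it arises from a potential.

\begin{prop}
Let $\omega:(0,\infty)\to(0,\infty)$ tend to infinity. There is $f\in\E$, with $q=2$, such that
$$
\liminf_{r\to\infty}\frac{n(r)\log r}{r\,\omega(r)}=0.
$$
\end{prop}
\begin{proof}
We write $\lambda=x-iy$ and set $\Pi=\{0<y\leq(1+x^2)^{1/4}+1\}$.

{\bf Step 1: a subharmonic weight.} We construct numbers $R_k\geq0$ and $T_k\geq1$, and continuous subharmonic functions $U_k$ on $\C$ which vanish for $y\leq0$. For $y>0$ they will satisfy:
\begin{enumerate}
\item[(A1)] $U_k=T_ky(1-2R_k^2/|\lambda|^2)$ if $|\lambda|\geq2R_k$;
\item[(A2)] $U_k\geq a_ky/\log(3+|\lambda|)$ on $\Pi$, for some $a_k\in(\frac14,\frac13]$;
\item[(A3)] $U_k\leq b_ky(1+|\lambda|)$, for some $b_k\in[1,2)$.
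\end{enumerate}
We start with $R_0=0$, $T_0=1$ and $U_0=\max\{y,0\}$. Given $U_k$, let $R$ be a large parameter with $\sqrt R\geq2R_k$. In this step, implied constants may depend on $U_k$. Set
$$
\rho=\frac{4R}{\log R},\qquad\eta=\frac1{\log R},\qquad\phi(\lambda)=\eta+(1-\eta)\Big(\frac{\sin(\lambda/2\rho)}{\lambda/2\rho}\Big)^2.
$$
Then $|\phi(\lambda)|\leq e^{|y|/\rho}$. On $\R$ we have $\eta\leq\phi\leq1$, and $\int_{-R}^R\phi=O(R/\log R)$. For $y>0$ define
$$
W(\lambda)=U_k(\lambda)+T_k\int_0^y\big(\re\phi(x-is)-1\big)\,ds.
$$
The integral equals $\im(\lambda-\int_0^\lambda\phi)$, so $W$ is subharmonic for $y>0$. For $|\lambda|\leq\sqrt R$ we have
\begin{equation}\label{inner}
W-U_k=O(y\log^2R/R).
\end{equation}
For $\sqrt R\leq|\lambda|\leq2R$, (A1) gives
\begin{equation}\label{outer}
W=T_k\Big(\int_0^y\re\phi(x-is)\,ds-\frac{2R_k^2y}{|\lambda|^2}\Big).
\end{equation}
In this range $|W|\leq2T_ke^{|\lambda|/\rho}y\leq2T_k\sqrt R\,y$. Treating $|\lambda|\leq\rho$ and $|\lambda|\geq\rho$ separately, we see that $W\leq y|\lambda|$ for large $R$. If in addition $\lambda\in\Pi$, then $y=O(\sqrt R)$, so that $\re\phi(x-is)\geq\eta-O(\sqrt R/\rho)$ in \eqref{outer}. Hence
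$$
W\geq(1-o(1))\frac{y}{\log R}\geq\frac{y}{3\log(3+|\lambda|)}.
$$

Let $R_{k+1}=R$ and $T_{k+1}=R^{2/3}$. The function $Z=T_{k+1}y(1-2R^2/|\lambda|^2)$ is harmonic for $y>0$. For large $R$ we have $Z<W$ on $|\lambda|=R$ and $Z>W$ on $|\lambda|=2R$. For $y>0$ we define
$$
U_{k+1}=\begin{cases}W,&|\lambda|\leq R,\\ \max\{W,Z\},&R\leq|\lambda|\leq2R,\\ Z,&|\lambda|\geq2R,\end{cases}
$$
and we extend by zero. The estimates above give (A1)--(A3) for large $R$. The function $U_{k+1}$ is subharmonic for $y>0$, and it is subharmonic across the real axis because it is non-negative on $\Pi$.

We need two further properties. First, in $|\lambda|<R$ the Riesz measure of $U_{k+1}$ is that of $U_k$ plus the measure $T_k(\phi(x)-1)dx/2\pi$ on the real axis. By (A1), its mass in this disc is at most
\begin{equation}\label{mass}
O(1)+\frac{T_k}{2\pi}\int_{-R}^R\phi\leq C_k\frac{R}{\log R},
\end{equation}
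where $C_k\geq1$ depends only on $U_k$.

Second, suppose that $|x-\pi\rho|\leq1$. Then $|\phi(x-is)|\leq R^{1/16}$ for $0\leq s\leq R/4$, while
$$\phi(x-is)=-(1+o(1))\rho^2s^{-2}e^{s/\rho},\qquad R/4\leq s\leq R.$$
By \eqref{outer}, on the unit disc about $\zeta_k=\pi\rho-iR/2$ we have, for large $R$,
\begin{equation}\label{negative}
U_{k+1}\leq T_k\big(R^{17/16}-cR^{9/8}/\log^3R\big)\leq-R.
\end{equation}

We fix $R$ so large that all of this holds, that $\omega(R/8)\geq(k+1)C_k$, and that $|U_{k+1}-U_k|\leq2^{-k-1}$ for $|\lambda|\leq\sqrt R$. The last condition can be met by \eqref{inner}. The functions $U_k$ converge locally uniformly to a subharmonic function $U$, and $|U-U_{k+1}|\leq1$ for $|\lambda|\leq2R_{k+1}$.

{\bf Step 2: the function $f$.} Let $\chi(\lambda)=\chi_0(y-(1+x^2)^{1/4})$, where $\chi_0$ is smooth, takes values in $[0,1]$, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$. By (A2), $U\geq0$ on the support of $\chi$ and $\int|\lambda^4\bar\partial\chi|^2e^{-2U}<\infty$. H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} gives a function $v$ with
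$$
\bar\partial v=\lambda^4\bar\partial\chi,\qquad\int_\C|v|^2e^{-2U}(1+|\lambda|^2)^{-2}<\infty.
$$
Then $f=\lambda^4\chi-v$ is entire. Let $\widetilde U(\lambda)$ be the mean of $U$ over the unit disc about $\lambda$. The sub-mean value property of $\log|f|$ and the concavity of the logarithm give
\begin{equation}\label{pointwise}
\log|f(\lambda)|\leq\widetilde U(\lambda)+C\log(2+|\lambda|).
\end{equation}
With (A3), this proves (E1) with $q=2$.

In the upper half-plane $v$ is holomorphic and $U=0$. Hence $f(\lambda)=\lambda^4+O(|\lambda|^2)$ for $\im\lambda\geq1$, and (E2) follows from Cauchy's estimate. If $f$ had finitely many zeros, this asymptotic formula and Hadamard's factorisation theorem would force $f$ to be a polynomial of degree four. However, $f(\zeta_k)\to0$ by \eqref{negative} and \eqref{pointwise}, while $|\zeta_k|\to\infty$. So (E3) holds.

{\bf Step 3: counting the zeros.} Let $R=R_{k+1}$ with $k$ large, and let $\lambda_0=iR/8$, so that $|f(\lambda_0)|\geq1$. Suppose that $|\lambda'-\lambda_0|\leq1$. Then $U_{k+1}(\lambda')=0$, and $\lambda'$ is at distance at least $R/10$ from the support of the Riesz measure of $U_{k+1}$. By \eqref{mass}, the mean of $U_{k+1}$ over the circle $|\lambda-\lambda'|=R/2$ is at most $(\log5)\,C_kR/\log R$.

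We average over $\lambda'$, use \eqref{pointwise}, and apply Jensen's formula to $f$ on the disc $|\lambda-\lambda_0|\leq R/2$. This gives
$$
n(R/8)\log2\leq(\log5)\,C_k\frac{R}{\log R}+C\log R,
$$
with $C$ independent of $k$. Since $\omega(R/8)\geq(k+1)C_k$, the assertion follows on taking $r=R_{k+1}/8$.
\end{proof}

\end{document}
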